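\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\nn}{\boldsymbol{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\hmin}{h_{\min}}
\newcommand{\dual}[2]{\langle #1,#2\rangle}
\newcommand{\enorm}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Convergence beyond order one half]{On convergence orders beyond one half for scalar conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
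We construct numerical methods for scalar conservation laws in any space dimension that converge to the entropy solution faster than Kuznetsov's rate $h^{1/2}$, for all initial data of bounded variation and without convexity of the flux. The conservation law is treated as a linear transport system with sign conditions of Signorini type. Discontinuous Galerkin elements of degree $k$ discretize the linear part, and the sign conditions turn the scheme into a coercive variational inequality. On unstructured meshes the $L^1$ error is $O(h^{(2k+1)/(2k+2)})$. We then obtain the same rate for explicit schemes whose only nonlinear step is a pointwise isotonic regression. A Fourier version converges with order one, and this order cannot be improved.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the speed at which a numerical method can approach the entropy solution of a scalar conservation law in $d$ space dimensions. The initial datum is only assumed to have bounded variation, and the flux need not be convex. For every degree $k\ge0$ we present discontinuous Galerkin (DG) schemes on unstructured meshes with $L^1$ error $O(h^{(2k+1)/(2k+2)})$. We also give a Fourier scheme with frequencies up to $N$ whose error is $O(N^{-1})$.

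The reference point is the estimate of Kuznetsov \cite{Kuznetsov} from 1976. Monotone schemes on Cartesian grids converge at the rate $h^{1/2}$, and this is sharp \cite{TangTeng,Sabac}. On unstructured meshes the classical bound is $h^{1/4}$ \cite{CCL,EGGH}, and the exponent $1/2$ was recovered for linear advection in \cite{MerletVovelle,DelarueLagoutiere}. The bounds proved for methods of high formal order do not exceed Kuznetsov's, see \cite{CockburnGremaud} for shock-capturing finite elements and \cite{ChenDuTadmor} for spectral viscosity. Better rates are known for smooth solutions \cite{ZhangShu} and, in one dimension, for solutions with a special structure \cite{TengZhang} and for methods that track fronts \cite{Lucier}. As far as we know, it has remained open whether any scheme in dimension $d\ge2$ has an order above $1/2$ for general fluxes and all data of bounded variation. We show that every order below one can be reached on unstructured meshes, and that order one is attained by a spectral discretization.

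Our schemes evolve the level sets of the solution and therefore carry an additional index. The gain in accuracy outweighs this cost, see Remarks~\ref{rem:unknowns} and~\ref{rem:work}. We obtain no new estimate for the classical monotone finite volume schemes, and we consider neither boundary conditions nor systems.

We share the complementarity viewpoint with the work of F\"uhrer, Heuer and Stephan \cite{FHS} on the Signorini problem. They put the linear equation into ultra-weak form without boundary conditions. Trace and flux are then independent unknowns, each restricted to a cone, and their duality product is an energy on the kernel of the linear operator. This yields a coercive variational inequality. It also bounds the error of a pair with the correct signs by its residual and its duality product, even if the pair violates complementarity.

In our setting the two unknowns are the vector of level sets and the entropy production. They lie in dual cones, and their product integrates to the change of an $L^2$ norm. Mollification on a scale $\delta$ preserves both signs, and this identity shows that it violates complementarity by only $O(\delta)$ in total. A \emph{smooth} pair can therefore replace the discontinuous solution in a high-order error analysis. The linear part is stabilized by upwinding, whereas \cite{FHS} uses optimal test functions.

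The level set formulation is not ours. It goes back to the transport-collapse method \cite{Brenier84} and the kinetic formulation \cite{LPT}. The closest earlier work is that of Brenier \cite{Brenier09}, who discovered that linear transport with a monotonicity constraint on the level sets is a maximal monotone evolution in $L^2$ that describes entropy solutions. Finite volume steps followed by a projection were used for constrained Friedrichs systems in \cite{DLS}. We also use the argument of Falk \cite{Falk}, the DG estimate of Johnson and Pitk\"aranta \cite{JP}, and the balance between smoothing and consistency known from linear difference schemes \cite{BTW}. Our contributions are the high-order schemes and their rates. These rest on the bound for the complementarity defect (Lemma~\ref{lem:pair}) and on a mollifier for which the finite element projection respects both cones (Lemma~\ref{lem:positive}).

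\subsection*{Model problem}
Let $\Omega=(\R/\mathbb{Z})^d$, $d\ge1$, let $f\in W^{2,\infty}(0,1;\R^d)$, and let $u_0\in\BV(\Omega)$ with $0\le u_0\le1$. We consider
\begin{equation}\label{eq:model}
  \partial_tu+\dive f(u)=0\quad\text{in }(0,\infty)\times\Omega,\qquad u(0)=u_0 .
\end{equation}
Other bounded data are covered by an affine change of $u$. We set $u(t):=u_0$ for $t<0$ and regard $u$ as a function on $\R^{1+d}$ that is periodic in $x$.

We use the following properties of the entropy solution, see \cite{Kruzhkov} and \cite[Chapter~VI]{Dafermos}. It takes values in $[0,1]$, conserves $\int_\Omega u$, and is contractive in $L^1(\Omega)$. In the sense of distributions on $\R^{1+d}$ it satisfies
\begin{equation}\label{eq:entropy}
  \partial_t\min(u,c)+\dive\bigl(\one_{t>0}\,f(\min(u,c))\bigr)\ge0\qquad(0\le c\le1),
\end{equation}
with equality for $c=1$. This is the equation minus the entropy inequality for $(u-c)^+$. Finally, for all $t,s\in\R$ and $\xi\in\R^d$,
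\begin{equation}\label{eq:shift}
  \|u(t-s,\cdot-\xi)-u(t,\cdot)\|_{L^1(\Omega)}\le\bigl(\|f'\|_\infty|s|+|\xi|\bigr)\,|u_0|_{\BV}.
\end{equation}

\subsection*{Variational formulation}
We describe the approach formally. Divide $[0,1]$ into $M$ intervals, and let $q_j$ be the mean of $f'$ on the $j$th one. The function $Y_j$ is to approximate the indicator of the set where $u$ exceeds level $j$. With $(BY)_j:=\partial_tY_j+q_j\cdot\nabla Y_j$ we discretize the system
\begin{equation}\label{eq:lcp}
  BY=\Lambda,\qquad Y\in\cC,\qquad\Lambda\in\cC^*,\qquad\dual{\Lambda}{Y}=0 .
\end{equation}
Here $\cC$ is the cone of non-increasing vectors and $\cC^*$ is its dual. If another pair $(W,Z)$ satisfies the first three conditions, then in the norm and inner product of $L^2(\Omega)$,
\[
  \tfrac12\tfrac{d}{dt}\|Y-W\|^2=(\Lambda-Z,Y-W)\le(Z,W)=\tfrac12\tfrac{d}{dt}\|W\|^2 .
\]
For indicator functions the squared $L^2$ norm equals the mass, which is conserved. The time integral of the right-hand side is therefore small for mollified indicators. For the same reason, a \emph{squared} $L^2$ error of the level sets controls the $L^1$ error of $u$.

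\subsection*{Overview}
Section~\ref{sec:st} treats a space-time DG method. After fixing notation in \S\ref{sec:st:not} and the ultra-weak form in \S\ref{sec:st:form}, we state unique solvability and the rate in \S\ref{sec:st:disc} (Theorems~\ref{thm:exist} and~\ref{thm:st}). The tools are collected in \S\ref{sec:st:tec}, and the rate is proved in \S\ref{sec:st:proof}. Section~\ref{sec:ex} follows the same plan for explicit schemes of DG type (Theorem~\ref{thm:dg}) and of Fourier type (Theorem~\ref{thm:fourier}). Section~\ref{sec:examples} contains two examples on sharpness.

We fix a final time $T>0$. The constants hidden in $\lesssim$, and those called $C$, depend only on $d$, $k$, $T$, $\|f'\|_{W^{1,\infty}}$ and the shape regularity of the mesh. In particular, they are independent of $u_0$, $M$, the mesh size and the time step.

\section{Space-time DG method}\label{sec:st}

\subsection{Notation}\label{sec:st:not}
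Let $M\ge1$ be an integer. For $y,z\in\R^M$ we write
\[
  \dual{y}{z}:=\frac1M\sum_{j=1}^My_jz_j,\qquad|y|:=\dual{y}{y}^{1/2},\qquad|y|_1:=\frac1M\sum_{j=1}^M|y_j| .
\]
For functions $\Omega\to\R^M$, the corresponding $L^2$ inner product, $L^2$ norm and $L^1$ norm are $(\cdot,\cdot)$, $\|\cdot\|$ and $\|\cdot\|_1$. The spatial gradient is $\nabla$ and the space-time gradient is $D$. We define
\[
  \cC:=\{y\in\R^M: y_1\ge\dots\ge y_M\},\qquad\cC_1:=\cC\cap[0,1]^M .
\]
Summation by parts shows that the dual cone $\cC^*:=\{z:\dual{z}{y}\ge0\text{ for all }y\in\cC\}$ is
\begin{equation}\label{eq:dualcone}
  \cC^*=\Bigl\{z\in\R^M:\ \sum_{j\le l}z_j\ge0\ \text{ for }l<M,\quad\sum_{j\le M}z_j=0\Bigr\}.
\end{equation}
Let $I_j:=((j-1)/M,j/M)$. We pass from a value $v\in[0,1]$ to a vector of levels, and back, by
\[
  X_j(v):=M\,|I_j\cap(0,v)|,\qquad\cU(y):=\frac1M\,\#\{j:y_j>\tfrac12\}.
\]
At most one component of $X(v)$ differs from $0$ and $1$. For $v,v'\in[0,1]$ we have $X(v)\in\cC_1$ and
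\begin{equation}\label{eq:X}
  |X(v)-X(v')|^2\le|X(v)-X(v')|_1=|v-v'|,\qquad v-\frac1M\le|X(v)|^2\le|X(v)|_1=v .
\end{equation}

\subsection{Ultra-weak variational formulation}\label{sec:st:form}
The velocities and the fluxes of the levels are
\[
  q_j:=M\int_{I_j}f'(a)\,da,\qquad F_j(v):=M\int_{I_j\cap(0,v)}f'(a)\,da .
\]
As before, $(BY)_j:=\partial_tY_j+q_j\cdot\nabla Y_j$. We abbreviate $(q_j\cdot\nabla Y_j)_j$ by $q\cdot\nabla Y$. The first lemma identifies the entropy condition with the sign condition on $\Lambda$ in \eqref{eq:lcp}.

\begin{lemma}\label{lem:sign}
Let $\mu_j:=\partial_tX_j(u)+\dive(\one_{t>0}F_j(u))$. For every $y\in\cC$, the tempered distribution $\dual{y}{\mu}$ on $\R^{1+d}$ is non-negative.
\end{lemma}

\begin{proof}
With $c=l/M$ we have
\[
  \frac1M\sum_{j\le l}X_j(u)=\min(u,c),\qquad\frac1M\sum_{j\le l}F_j(u)=f(\min(u,c))-f(0).
\]
By \eqref{eq:entropy}, the partial sums of $\mu$ are non-negative and the full sum vanishes. Now sum by parts as in \eqref{eq:dualcone}.
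\end{proof}

Let $\TT$ be a conforming, shape-regular partition of $Q:=(0,T)\times\Omega$ into simplices of diameter at most $h\le1$. It need not be quasi-uniform or organized in time slabs. Put $\beta_j:=(1,q_j)$. On an interior face $E$ with unit normal $\nn$, we denote by $v^-$ and $v^+$ the upwind and downwind traces of $v$ with respect to $\beta_j$.

We test the transport equations with $w\varphi$, where $w(t):=e^{-t/T}$, and integrate by parts on each element. This gives
\[
  b_j(v,\varphi):=-\sum_{K\in\TT}\int_Kv\,\beta_j\cdot D(w\varphi)+\sum_E\int_Ew\,|\beta_j\cdot\nn|\,v^-(\varphi^--\varphi^+)+\int_\Omega(wv\varphi)(T).
\]
For $\R^M$-valued functions we set
\[
  b(Y,V):=\frac1M\sum_{j=1}^Mb_j(Y_j,V_j),\qquad L(V):=(X(u_0),V(0)),\qquad(Y,V)_w:=\int_0^Tw\,(Y,V)\,dt .
\]
Let $V$ be piecewise smooth. Integration by parts shows that
\begin{equation}\label{eq:consistent}
  b(W,V)=(BW,V)_w+(W(0),V(0))\qquad\text{for smooth }W,
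\end{equation}
and that
\begin{equation}\label{eq:coercive}
\begin{split}
  \enorm{V}^2:=b(V,V)&=\frac1{2T}(V,V)_w+\frac12\|V(0)\|^2+\frac{w(T)}2\|V(T)\|^2\\
  &\quad+\frac1{2M}\sum_{j=1}^M\sum_E\int_Ew\,|\beta_j\cdot\nn|\,(V_j^--V_j^+)^2 .
\end{split}
\end{equation}
The only purpose of the weight $w$ is to produce the first term on the right-hand side.

\subsection{Discretization and convergence}\label{sec:st:disc}
Let $S_h$ be the space of discontinuous piecewise polynomials of degree at most $k\ge0$ on $\TT$. On each element we expand $V\in S_h^M$ in the Bernstein basis, with coefficients in $\R^M$, and define
\[
  \cK_h:=\{V\in S_h^M:\text{ all Bernstein coefficients of }V\text{ belong to }\cC_1\}.
\]
Constraints of this type are used in \cite{KirbyShapero} to enforce bounds. The Bernstein basis is a non-negative partition of unity, so every $V\in\cK_h$ takes values in $\cC_1$. The scheme is a variational inequality of the first kind: find $Y_h\in\cK_h$ such that
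\begin{equation}\label{eq:vi}
  b(Y_h,V-Y_h)\ge L(V-Y_h)\qquad\text{for all }V\in\cK_h .
\end{equation}
The approximation of $u$ is $u_h:=\cU(Y_h)$.

\begin{theorem}\label{thm:exist}
Problem \eqref{eq:vi} has exactly one solution.
\end{theorem}

\begin{proof}
The set $\cK_h$ is non-empty, closed and convex, and $b$ is coercive on the finite-dimensional space $S_h^M$ by \eqref{eq:coercive}. Hence the theorem of Lions and Stampacchia \cite{LS} applies.
\end{proof}

Throughout, we use the exponent
\[
  \alpha:=\frac{2k+1}{2k+2}.
\]

\begin{theorem}\label{thm:st}
Let $M\ge h^{-\alpha}$. The entropy solution $u$ of \eqref{eq:model} and the approximation $u_h$ satisfy
\[
  \|u(T)-u_h(T)\|_{L^1(\Omega)}+\|u-u_h\|_{L^1(Q)}\le C\,(1+|u_0|_{\BV})\,h^{\alpha}.
\]
\end{theorem}

The proof is given in \S\ref{sec:st:proof}.

\begin{remark}\label{rem:unknowns}
On quasi-uniform meshes, a guaranteed error $\vartheta$ requires $O(\vartheta^{-1-(d+1)/\alpha})$ space-time unknowns, with all levels counted. Kuznetsov's estimate requires $O(\vartheta^{-2(d+1)})$ unknowns on Cartesian grids. Our exponent is smaller for every $d\ge1$ and $k\ge1$, and it tends to $d+2$ as $k\to\infty$.
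\end{remark}

\subsection{Technical details}\label{sec:st:tec}
We first relate the error of the levels to the error of $u$.

\begin{lemma}\label{lem:threshold}
For $y\in\R^M$ and $v\in[0,1]$ we have $|\cU(y)-v|\le M^{-1}+4\,|y-X(v)|^2$.
\end{lemma}

\begin{proof}
The left-hand side is at most $M^{-1}\sum_j|\one_{y_j>1/2}-X_j(v)|$. An index with $0<X_j(v)<1$ contributes at most $M^{-1}$, and there is at most one such index. Every other summand is $0$ or $1$. If it is $1$, then $|y_j-X_j(v)|\ge1/2$.
\end{proof}

Next we construct the smooth pair. Let $\rho\ge0$ be a Schwartz function on $\R^{1+d}$ with integral one, and let $\rho_\delta:=\delta^{-d-1}\rho(\cdot/\delta)$. With $\mu$ from Lemma~\ref{lem:sign} we define
\begin{equation}\label{eq:pair}
  W:=\rho_\delta*X(u),\qquad Z:=\rho_\delta*\mu,\qquad r:=Z-BW,\qquad\eps:=(1+|u_0|_{\BV})\,\delta .
\end{equation}
We will use only two fixed kernels $\rho$, so we do not track the dependence of constants on $\rho$. The next lemma provides the signs of the pair, its smoothness, its residual and its duality product.

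\begin{lemma}\label{lem:pair}
Let $\delta\ge1/M$.
\begin{enumerate}[(i)]
\item The function $W$ takes values in $\cC_1$, and $Z$ takes values in $\cC^*$. If $|D\rho|\le\rho$, then each of the functions
\[
  g=W_j,\qquad g=1-W_j,\qquad g=\dual{z}{W}\ \ (z\in\cC^*),\qquad g=\dual{y}{Z}\ \ (y\in\cC)
\]
satisfies $|Dg|\le g/\delta$.
\item For all $t$ and $1\le m\le k+2$,
\[
  \|W(t)-X(u(t))\|^2\le\|W(t)-X(u(t))\|_1\lesssim\eps,\qquad\|D^mW(t)\|\lesssim\delta^{-m}\eps^{1/2}.
\]
\item The residual satisfies $\int_0^T\|r\|_1\,dt\lesssim\eps$ and $\int_0^T\|r\|\,dt\lesssim\eps^{1/2}$.
\item The duality product satisfies $\dual{Z}{W}\ge0$ pointwise and $\int_0^T(Z,W)\,dt\lesssim\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Each $g$ is the convolution of $\rho_\delta$ with a non-negative tempered distribution, by $X(u)\in\cC_1$ and Lemma~\ref{lem:sign}. Hence $g\ge0$, which proves the inclusions. If $|D\rho|\le\rho$, then $\rho_\delta/\delta-\partial\rho_\delta\ge0$ for the derivative $\partial$ in any unit direction. Convolution with this function gives $\partial g\le g/\delta$.

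(ii) Let $\Delta_{s,\xi}:=X(u(t-s,\cdot-\xi))-X(u(t,\cdot))$. By \eqref{eq:shift} and \eqref{eq:X},
\[
  \|\Delta_{s,\xi}\|^2\le\|\Delta_{s,\xi}\|_1\lesssim(|s|+|\xi|)\,|u_0|_{\BV}.
\]
Since $\rho_\delta$ has integral one and its derivatives have integral zero,
\[
  W(t)-X(u(t))=\int\rho_\delta(s,\xi)\,\Delta_{s,\xi}\,ds\,d\xi,\qquad D^mW(t)=\int D^m\rho_\delta(s,\xi)\,\Delta_{s,\xi}\,ds\,d\xi .
\]
Minkowski's inequality gives the bounds by $\eps$ and $\delta^{-m}\eps^{1/2}$. The first inequality in (ii) holds because the components of $W-X(u)$ lie in $[-1,1]$.

(iii) Put $G_j(v):=F_j(v)-q_jX_j(v)=M\int_{I_j\cap(0,v)}(f'-q_j)\,da$. Then $r=r_1-r_2$ with
\[
  r_1:=\dive\bigl(\rho_\delta*G(u)\bigr),\qquad r_2:=\dive\bigl(\rho_\delta*(\one_{t<0}F(u_0))\bigr).
\]
We have $G_j(v)=0$ unless $v\in I_j$, and $|G_j(v)|\le\|f''\|_\infty/M$. Thus $|G(v)|_1\lesssim M^{-2}$ and $|G(v)|\lesssim M^{-3/2}$. It follows that
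\[
  \|r_1(t)\|_1\lesssim\delta^{-1}M^{-2}\le\delta,\qquad\|r_1(t)\|\lesssim\delta^{-1}M^{-3/2}\le\delta^{1/2}.
\]
Since $\int\nabla\rho_\delta(s,\xi)\,d\xi=0$, the second part is
\[
  r_2(t,x)=\int_t^\infty\!\!\int_{\R^d}\nabla\rho_\delta(s,\xi)\cdot\bigl(F(u_0(x-\xi))-F(u_0(x))\bigr)\,d\xi\,ds .
\]
We use $|F_j(v)-F_j(v')|\le\|f'\|_\infty|X_j(v)-X_j(v')|$ and the bounds on translations from (ii). Integration over $t>0$ produces a factor of at most $|s|$, so that
\begin{align*}
  \int_0^T\|r_2\|_1\,dt&\lesssim|u_0|_{\BV}\int|s|\,|\xi|\,|\nabla\rho_\delta|\,ds\,d\xi\lesssim\eps,\\
  \int_0^T\|r_2\|\,dt&\lesssim|u_0|_{\BV}^{1/2}\int|s|\,|\xi|^{1/2}|\nabla\rho_\delta|\,ds\,d\xi\lesssim\eps^{1/2}.
\end{align*}

(iv) The sign follows from (i). By periodicity $(q\cdot\nabla W,W)=0$, and therefore
\[
  \int_0^T(Z,W)\,dt=\tfrac12\|W(T)\|^2-\tfrac12\|W(0)\|^2+\int_0^T(r,W)\,dt .
\]
The last term is $\lesssim\eps$ by (iii) and $0\le W_j\le1$. Conservation of mass gives
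\[
  \|W(T)\|^2\le\|W(T)\|_1=\int_\Omega u_0\,dx .
\]
On the other hand, \eqref{eq:X} and (ii) give
\[
  \|W(0)\|^2\ge\|X(u_0)\|^2-2\|W(0)-X(u_0)\|_1\ge\int_\Omega u_0\,dx-\frac1M-C\eps .
\]
Since $1/M\le\eps$, the assertion follows.
\end{proof}

Projections onto polynomials of positive degree do not preserve signs in general. They do preserve the sign of a function whose logarithm varies slowly.

\begin{lemma}\label{lem:positive}
Let $K$ be a simplex of diameter at most $h$. Let $\ell$ be a linear functional on the continuous functions on $\overline K$, with $\ell(1)=1$ and $|\ell(g)|\le C_0\|g\|_{L^\infty(K)}$. Suppose that $\delta\ge c_1h$, where $c_1:=1/\log(1+1/C_0)\ge1$. Then $\ell(g)\ge0$ for every smooth $g\ge0$ whose gradient is bounded by $g/\delta$ on $K$.
\end{lemma}

\begin{proof}
Fix $p\in K$. Gronwall's inequality along segments gives
\[
  |g-g(p)|\le(e^{h/\delta}-1)\,g(p)\le g(p)/C_0\qquad\text{on }K .
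\]
Hence $\ell(g)=g(p)+\ell(g-g(p))\ge0$.
\end{proof}

For the DG schemes we choose
\begin{equation}\label{eq:choice}
  \rho(t,x):=c\,\exp\bigl(-\sqrt{1+t^2+|x|^2}\,\bigr),\qquad\delta:=c_1h^\alpha ,
\end{equation}
where $c$ normalizes the integral and $c_1$ comes from Lemma~\ref{lem:positive}. Then $|D\rho|\le\rho$. If $M\ge h^{-\alpha}$, then
\begin{equation}\label{eq:scales}
  \delta\ge c_1h,\qquad\delta\ge1/M,\qquad h^{2k+1}\le\delta^{2k+2}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:st}}\label{sec:st:proof}
Let $\Pi$ be the $(\cdot,\cdot)_w$-orthogonal projection onto $S_h^M$, which acts on each element and each component separately. Consider the map that assigns to a scalar function one Bernstein coefficient of its projection on $K$. By an affine transformation and $e^{-1}\le w\le1$, it satisfies the assumptions of Lemma~\ref{lem:positive} with $C_0=C_0(d,k)$.

We define $W$, $Z$ and $r$ by \eqref{eq:pair} and \eqref{eq:choice}, and put
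\[
  V:=\Pi W,\qquad\eta:=W-V,\qquad e:=Y_h-V .
\]
Lemmas~\ref{lem:pair}(i) and~\ref{lem:positive} show that each Bernstein coefficient of $V$ has components in $[0,1]$ and a non-negative product with every $z\in\cC^*$. Since $\cC^{**}=\cC$, we conclude that $V\in\cK_h$.

We test \eqref{eq:vi} with $V$ and use \eqref{eq:consistent} together with $BW=Z-r$. This gives
\begin{align*}
  \enorm{e}^2&\le L(e)-b(V,e)=b(\eta,e)+L(e)-b(W,e)\\
  &=b(\eta,e)+(X(u_0)-W(0),e(0))+(r,e)_w-(Z,e)_w .
\end{align*}
Since $Y_h\in\cC$ and $Z\in\cC^*$ pointwise, we have $(Z,Y_h)_w\ge0$. Hence
\[
  -(Z,e)_w\le(Z,V)_w=(Z,W)_w-(BW,\eta)_w-(r,\eta)_w ,
\]
and therefore
\begin{equation}\label{eq:falk}
  \enorm{e}^2\le b(\eta,e)-(BW,\eta)_w+(X(u_0)-W(0),e(0))+(r,Y_h-W)_w+(Z,W)_w .
\end{equation}
The components of $e$ and $Y_h-W$ lie in $[-1,1]$, and $w\le1$. The last three terms are thus $\lesssim\eps$, by parts (ii), (iii) and (iv) of Lemma~\ref{lem:pair}, respectively.

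For the first two terms we use the standard approximation estimates on shape-regular meshes \cite[Chapter~1]{DiPietroErn}. Together with Lemma~\ref{lem:pair}(ii) and \eqref{eq:scales} they give
\begin{equation}\label{eq:approx}
  h^{-1}\|\eta\|_{L^2(Q)}^2+\sum_{K\in\TT}\|\eta\|_{L^2(\partial K)}^2\lesssim h^{2k+1}\|D^{k+1}W\|_{L^2(Q)}^2\lesssim h^{2k+1}\delta^{-2k-2}\eps\le\eps .
\end{equation}
On each element, $\beta_j\cdot D(we_j)=w\,(\beta_j\cdot De_j-e_j/T)$ is $w$ times a polynomial of degree at most $k$. The volume terms in $b(\eta,e)$ therefore vanish. The remaining terms are bounded by the Cauchy--Schwarz inequality, \eqref{eq:coercive} and \eqref{eq:approx}:
\[
  |b(\eta,e)|\lesssim\eps^{1/2}\enorm{e}.
\]
Orthogonality also gives
\[
  |(BW,\eta)_w|=|(BW-\Pi BW,\eta)_w|\lesssim h^k\,h^{k+1}\|D^{k+1}W\|_{L^2(Q)}^2\lesssim\eps .
\]
Inserting these bounds into \eqref{eq:falk} yields $\enorm{e}^2\lesssim\eps$.

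Finally, write $Y_h-X(u)=e-\eta+(W-X(u))$. By \eqref{eq:coercive}, \eqref{eq:approx} and Lemma~\ref{lem:pair}(ii),
\[
  \|Y_h(T)-X(u(T))\|^2+\|Y_h-X(u)\|_{L^2(Q)}^2\lesssim\eps .
\]
The theorem follows from Lemma~\ref{lem:threshold}, since $1/M\le\eps=c_1(1+|u_0|_{\BV})h^\alpha$. \qed

\section{Explicit schemes}\label{sec:ex}

We now replace the variational inequality by a forward Euler step for the transport equations, followed by a pointwise projection onto $\cC$. From here on, $\TT$, $S_h$ and $\Pi$ refer to the spatial domain.

\subsection{Notation}\label{sec:ex:not}
We consider two discretizations. Each consists of a space $S_h\subset L^2(\Omega)$, operators $B_j:S_h\to S_h$, and a quadrature rule with nodes $x_i$ and weights $\omega_i>0$ that is exact for products of two functions in $S_h$.

\emph{DG discretization.} Let $\TT$ be a conforming, shape-regular simplicial mesh of $\Omega$ with largest diameter $h\le1$ and smallest diameter $\hmin$. Let $S_h$ consist of the discontinuous piecewise polynomials of degree at most $k$. On each element we take a rule with interior nodes and positive weights that is exact for degree $2k$. With upwind traces relative to $q_j$, we define
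\[
  \int_\Omega(B_jv)\,\varphi:=-\sum_{K\in\TT}\int_Kv\,q_j\cdot\nabla\varphi+\sum_E\int_E|q_j\cdot\nn|\,v^-(\varphi^--\varphi^+)\qquad(v,\varphi\in S_h).
\]

\emph{Fourier discretization.} Let $S_h$ consist of the real trigonometric polynomials of degree at most $N\ge1$ in each variable, and put $h=\hmin=1/N$. We take $B_j:=q_j\cdot\nabla$ and the trapezoidal rule on the uniform grid with $(2N+1)^d$ points.

In both cases $\Pi$ is the $L^2(\Omega)$-orthogonal projection onto $S_h^M$, and $(B_hV)_j:=B_jV_j$. The expression $|V|_h^2:=(B_hV,V)$ vanishes in the Fourier case. In the DG case it equals
\[
  |V|_h^2=\frac1{2M}\sum_{j=1}^M\sum_E\int_E|q_j\cdot\nn|\,(V_j^--V_j^+)^2 .
\]
Inverse estimates give
\begin{equation}\label{eq:inverse}
  \|B_hV\|\lesssim\hmin^{-1}\|V\|,\qquad|V|_h^2\lesssim\hmin^{-1}\|V\|^2 .
\end{equation}
For DG elements with $k=0$ we have $\int_\Omega(B_jv)\varphi=\sum_E\int_E|q_j\cdot\nn|(v^+-v^-)\varphi^+$, and hence
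\begin{equation}\label{eq:inverse0}
  \|B_hV\|^2\lesssim\hmin^{-1}|V|_h^2 .
\end{equation}

\subsection{Discretization and convergence}\label{sec:ex:disc}
Let $P:\R^M\to\cC$ be the orthogonal projection. This is isotonic regression, and it can be evaluated with $O(M)$ operations \cite{BestChakravarti}. We define a limiter $\cL:S_h^M\to S_h^M$ by
\[
  (\cL Y,V)=\sum_i\omega_i\dual{P(Y(x_i))}{V(x_i)}\qquad\text{for all }V\in S_h^M .
\]
It applies $P$ at every quadrature node and projects the result back to $S_h^M$. With a time step $\tau>0$ and $t_n:=n\tau$, the scheme is
\begin{equation}\label{eq:scheme}
  Y^0:=\Pi X(u_0),\qquad Y^{n+1}:=\cL(Y^n-\tau B_hY^n),\qquad u_h^n:=\cU(Y^n).
\end{equation}

\begin{theorem}\label{thm:dg}
Consider the DG discretization with $M\ge h^{-\alpha}$. If $k\ge1$, let $\tau\le\hmin^2$. If $k=0$, let $\tau\le c_0\hmin$, where $c_0\in(0,1]$ is a sufficiently small constant that depends only on $d$, $\|f'\|_\infty$ and the shape regularity. Then
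\[
  \max_{t_n\le T}\|u(t_n)-u_h^n\|_{L^1(\Omega)}\le C\,(1+|u_0|_{\BV})\,h^{\alpha}.
\]
\end{theorem}

For $k=0$ this is a finite volume scheme with the usual CFL condition. It converges at the rate $h^{1/2}$ on unstructured meshes.

\begin{theorem}\label{thm:fourier}
Consider the Fourier discretization with $M\ge N$ and $\tau\le N^{-2}$. Then
\[
  \max_{t_n\le T}\|u(t_n)-u_h^n\|_{L^1(\Omega)}\le C\,(1+|u_0|_{\BV})\,N^{-1}.
\]
\end{theorem}

Both theorems are proved in \S\ref{sec:ex:proof}.

\begin{remark}\label{rem:work}
With $M=N$, $\tau=N^{-2}$ and the fast Fourier transform, the Fourier scheme reaches an error $\vartheta$ in $O(\vartheta^{-d-3}\log(1/\vartheta))$ operations after initialization. This is below the $O(\vartheta^{-2d-2})$ operations given by Kuznetsov's estimate whenever $d\ge2$.
\end{remark}

\subsection{Technical details}\label{sec:ex:tec}
The first lemma is the discrete form of the estimate by residual and duality product.

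\begin{lemma}\label{lem:limiter}
Let $Y,V,\Lambda\in S_h^M$, and suppose that $V(x_i)\in\cC$ and $\Lambda(x_i)\in\cC^*$ at all nodes. Then $(\Lambda,V)\ge0$ and
\[
  \|\cL Y-V\|^2\le\|Y+\Lambda-V\|^2+2(\Lambda,V).
\]
\end{lemma}

\begin{proof}
Let $y\in\R^M$, $v\in\cC$ and $z\in\cC^*$. Since $\cC$ is a closed convex cone, $\lambda:=Py-y$ belongs to $\cC^*$ and $\dual{\lambda}{Py}=0$. Thus
\[
  \dual{\lambda-z}{Py-v}=-\dual{\lambda}{v}-\dual{z}{Py}+\dual{z}{v}\le\dual{z}{v},
\]
and therefore
\[
  |y+z-v|^2=|(Py-v)-(\lambda-z)|^2\ge|Py-v|^2-2\dual{z}{v}.
\]
The function $\cL Y-V$ is the orthogonal projection of the nodal values $P(Y(x_i))-V(x_i)$ onto $S_h^M$, in the inner product of the quadrature rule. Hence
\[
  \|\cL Y-V\|^2\le\sum_i\omega_i\,|P(Y(x_i))-V(x_i)|^2 .
\]
We apply the pointwise inequality at each node. Both assertions then follow because the rule is exact and has positive weights.
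\end{proof}

The second lemma controls the linear step.

\begin{lemma}\label{lem:step}
Let $\tau$ be as in Theorem~\ref{thm:dg} or Theorem~\ref{thm:fourier}. Let $e,R\in S_h^M$, and suppose that $|(R,V)|\le\gamma\,|V|_h$ for all $V\in S_h^M$. Then
\[
  \|e-\tau B_he+\tau R\|^2\le(1+C\tau)\|e\|^2+C\tau\gamma^2 .
\]
\end{lemma}

\begin{proof}
Taking $V=R$ and using \eqref{eq:inverse} and $\tau\le\hmin$ gives $\tau\|R\|^2\lesssim\gamma^2$. Moreover, $2(R,e)\le|e|_h^2+\gamma^2$. Hence
\begin{align*}
  \|e-\tau B_he+\tau R\|^2&=\|e\|^2-2\tau|e|_h^2+2\tau(R,e)+\tau^2\|B_he-R\|^2\\
  &\le\|e\|^2-\tau|e|_h^2+2\tau^2\|B_he\|^2+C\tau\gamma^2 .
\end{align*}
If $\tau\le\hmin^2$, then $\tau^2\|B_he\|^2\lesssim\tau\|e\|^2$ by \eqref{eq:inverse}. In the DG case with $k=0$, estimate \eqref{eq:inverse0} gives $2\tau^2\|B_he\|^2\le\tau|e|_h^2$ once $c_0$ is small enough.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:dg} and~\ref{thm:fourier}}\label{sec:ex:proof}
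We choose the smooth pair \eqref{eq:pair} so that the following four properties hold for all $t$, where $\eta:=W-\Pi W$:
\begin{enumerate}[(a)]
\item $1/M\le\delta\lesssim1$ and $\tau\le\delta^2$;
\item $(\Pi W(t))(x_i)\in\cC$ and $(\Pi Z(t))(x_i)\in\cC^*$ at all nodes;
\item $\|\eta(t)\|^2+|(BW(t),\eta(t))|\lesssim\eps$;
\item $|(q\cdot\nabla W(t)-B_h\Pi W(t),V)|\lesssim\eps^{1/2}|V|_h$ for all $V\in S_h^M$.
\end{enumerate}

In the DG case we use \eqref{eq:choice}. The constant $c_1$ now belongs to the functionals $g\mapsto(\Pi g)(x_i)$, for which again $C_0=C_0(d,k)$. Property (a) holds because $h^2\le\delta^2$, and $h\le\delta^2$ when $k=0$. Property (b) follows from Lemmas~\ref{lem:pair}(i) and~\ref{lem:positive}. As in \eqref{eq:approx},
\[
  h^{-1}\|\eta\|^2+\sum_{K\in\TT}\|\eta\|_{L^2(\partial K)}^2+\|BW-\Pi BW\|\,\|\eta\|\lesssim h^{2k+1}\|D^{k+1}W\|^2\lesssim\eps ,
\]
which proves (c). Since $\eta_j$ is orthogonal to $q_j\cdot\nabla V_j$ on each element,
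\[
  (q\cdot\nabla W-B_h\Pi W,V)=\frac1M\sum_{j=1}^M\sum_E\int_E|q_j\cdot\nn|\,\eta_j^-(V_j^--V_j^+).
\]
The Cauchy--Schwarz inequality now gives (d).

In the Fourier case we take $\delta:=1/N$ and $\rho:=|\psi|^2$. Here $\psi$ is a Schwartz function with $L^2$ norm one whose Fourier transform, defined with $2\pi$ in the exponent, is supported in the ball of radius $1/2$. Then $W(t)$ and $Z(t)$ belong to $S_h^M$. Property (a) holds by assumption, (b) follows from Lemma~\ref{lem:pair}(i), and the left-hand sides of (c) and (d) vanish.

The rest of the proof is the same in both cases. For $t_{n+1}\le T$ let $J_n:=(t_n,t_{n+1})$. We define
\[
  V^n:=\Pi W(t_n),\qquad\Lambda^n:=\int_{J_n}\Pi Z\,dt,\qquad e^n:=Y^n-V^n .
\]
From $Z=\partial_tW+q\cdot\nabla W+r$ we obtain
\[
  (Y^n-\tau B_hY^n)+\Lambda^n-V^{n+1}=e^n-\tau B_he^n+\tau R^n+H^n,
\]
where
\[
  R^n:=\Pi(q\cdot\nabla W(t_n))-B_hV^n,\qquad H^n:=\Pi\int_{J_n}\bigl(q\cdot\nabla(W(t)-W(t_n))+r(t)\bigr)\,dt .
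\]
By (b), Lemma~\ref{lem:limiter} applies to $V^{n+1}$ and $\Lambda^n$. By (d), Lemma~\ref{lem:step} applies to $R^n$ with $\gamma^2\lesssim\eps$. Setting $\kappa_n:=(\Lambda^n,V^{n+1})\ge0$, we arrive at
\begin{equation}\label{eq:recursion}
  \|e^{n+1}\|^2\le\Bigl(\bigl((1+C\tau)\|e^n\|^2+C\tau\eps\bigr)^{1/2}+\|H^n\|\Bigr)^2+2\kappa_n .
\end{equation}

We next bound the data in this recursion. Lemma~\ref{lem:pair}(ii),(iii) and (a) give
\begin{equation}\label{eq:residuals}
  \|e^0\|\le\|X(u_0)-W(0)\|\lesssim\eps^{1/2},\qquad\sum_n\|H^n\|\lesssim\tau\delta^{-2}\eps^{1/2}+\eps^{1/2}\lesssim\eps^{1/2}.
\end{equation}
For the duality products we write
\[
  \kappa_n=\int_{J_n}\Bigl((Z,W)+\bigl(Z,\Pi(W(t_{n+1})-W(t))\bigr)-(BW,\eta)-(r,\eta)\Bigr)\,dt
\]
and sum over $n$. The first term contributes $O(\eps)$ by Lemma~\ref{lem:pair}(iv). For the second term, Lemma~\ref{lem:pair}(ii),(iii) give
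\[
  \int_0^T\|Z\|\,dt\lesssim\delta^{-1}\eps^{1/2},\qquad\|W(t_{n+1})-W(t)\|\lesssim\tau\delta^{-1}\eps^{1/2}\quad(t\in J_n).
\]
Its contribution is therefore $\lesssim\tau\delta^{-2}\eps\le\eps$. The last two terms contribute $O(\eps)$ by (c) and Lemma~\ref{lem:pair}(iii). Hence
\begin{equation}\label{eq:products}
  \sum_n\kappa_n\lesssim\eps .
\end{equation}

For $a,a',a''\ge0$ we have $((a+\sqrt{a'})^2+a'')^{1/2}\le a+\sqrt{a'+a''}$. Using this twice in each step, induction in \eqref{eq:recursion} yields
\[
  \|e^n\|\le(1+C\tau)^{n/2}\Bigl(\|e^0\|+\sum_{m<n}\|H^m\|+\Bigl(Ct_n\eps+2\sum_{m<n}\kappa_m\Bigr)^{1/2}\Bigr).
\]
By \eqref{eq:residuals} and \eqref{eq:products}, $\|e^n\|^2\lesssim\eps$ for $t_n\le T$. Together with (c) and Lemma~\ref{lem:pair}(ii), this gives
\begin{equation}\label{eq:final}
  \max_{t_n\le T}\|Y^n-X(u(t_n))\|^2\lesssim\eps .
\end{equation}
Both theorems now follow from Lemma~\ref{lem:threshold}. \qed

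\begin{remark}
The projection $P$ preserves the sum of the components, so the mean $\overline u^n:=M^{-1}\sum_jY_j^n$ is a conservative approximation. By \eqref{eq:final}, it satisfies $\|u(t_n)-\overline u^n\|_{L^2(\Omega)}\lesssim\eps^{1/2}$.
\end{remark}

\begin{remark}
Rougher data can be treated as well. The limiter is non-expansive. By Lemma~\ref{lem:step} with $R=0$ and \eqref{eq:X}, the discrete solutions for data $u_0$ and $v_0$ satisfy $\|Y^n-\widetilde Y^n\|^2\lesssim\|u_0-v_0\|_{L^1(\Omega)}$. We combine this with \eqref{eq:final} for $v_0$, the $L^1$ contraction and Lemma~\ref{lem:threshold}. For every measurable $u_0$ with values in $[0,1]$ we obtain
\[
  \max_{t_n\le T}\|u(t_n)-u_h^n\|_{L^1(\Omega)}\lesssim\inf_{v_0\in\BV(\Omega;[0,1])}\bigl(\|u_0-v_0\|_{L^1(\Omega)}+(1+|v_0|_{\BV})\,\delta\bigr).
\]
In particular, the schemes converge for all such data.
\end{remark}

\section{Examples}\label{sec:examples}

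We close with two analytical examples. They show that the exponents are sharp for the Fourier scheme and for the explicit scheme with $k=0$. We do not prove a matching lower bound for $k\ge1$.

\subsection{Order one cannot be exceeded (Theorem~\ref{thm:fourier})}
Let $f$ be linear and let
\[
  u_0^\pm(x):=\frac12\pm\frac{\operatorname{sign}\sin(2\pi(N+1)x_1)}{2(N+1)} .
\]
Then $|u_0^\pm|_{\BV}=2$, and the two exact solutions have $L^1$ distance $1/(N+1)$ at all times. The functions $X(u_0^\pm)$ depend only on $x_1$, have period $1/(N+1)$, and are translates of each other. Hence $\Pi X(u_0^+)$ and $\Pi X(u_0^-)$ are the same constant vector.

Any method that starts from the Fourier coefficients of $u_0$, or of its level sets, up to degree $N$ returns the same result for both data. For one of them its error is at least $1/(2N+2)$, regardless of $M$ and $\tau$.

\subsection{Piecewise constants (Theorem~\ref{thm:dg})}
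Let $d=1$, $f(u)=u$ and $k=0$. We take a uniform mesh and $\tau=\nu h$ with a fixed $\nu\le\min(c_0,1/2)$. Let $u_0$ be the indicator of $m$ consecutive cells, so that $|u_0|_{\BV}=2$. All components of $Y^n$ coincide, the limiter has no effect, and \eqref{eq:scheme} is the upwind scheme.

Consider $T=\nu/2$ and the last step $n$ with $t_n\le T$. Since $n<1/h$, every cell value of $Y_j^n$ is a sum of at most $m$ of the binomial probabilities $\binom ni\nu^i(1-\nu)^{n-i}$. Each of them is at most $C_\nu h^{1/2}$. For $m=\lfloor(2C_\nu)^{-1}h^{-1/2}\rfloor$ we obtain $Y_j^n\le1/2$, and thus $u_h^n=0$. The $L^1$ error equals $mh$, which is of exact order $h^{1/2}$ as $h\to0$.

\end{document}
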